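\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\title{New lower bounds for Property B of non-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\alpha<1/2$ there is a $c>0$ such that every hypergraph
whose edges satisfy $\sum_E 2^{-|E|}|E|^{-\alpha}\le c$ is $2$-colorable.
Hence a non-$2$-colorable hypergraph with all edges of size at least $n$ has
$\sum_E2^{-|E|}\ge n^{1/2-o(1)}$. This shows that the extremal function in a
1963 problem of Erd\H{o}s grows polynomially; the previous lower bound was
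$\Omega(\log n)$. The proof defines a potential on fractional colorings, and examines a point where
this potential is smallest. The result extends to any number of colors.
\end{abstract}

\section{Introduction}

A hypergraph $H=(V,\cE)$ consists of a finite set $V$ and a family $\cE$ of
nonempty subsets of $V$, called edges. It is \emph{$r$-colorable} if $V$ can be
colored with $r$ colors so that no edge is monochromatic, and it has
\emph{Property B} if it is $2$-colorable. It is \emph{$n$-uniform} if all edges
have size $n$, and \emph{linear} if no two edges share more than one vertex. Put
$$q(H)=\sum_{E\in\cE}2^{-|E|},\qquad
q_\alpha(H)=\sum_{E\in\cE}\frac{2^{-|E|}}{|E|^{\alpha}}.$$
Let $f(n)$ be the infimum of $q(H)$ over all non-$2$-colorable $H$ whose edges
have size \emph{at least} $n$. Logarithms are natural.

A uniformly random coloring shows that $f(n)\ge1/2$. Erd\H{o}s \cite{Er64}
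found non-$2$-colorable $n$-uniform hypergraphs with $O(n^22^n)$ edges, so
$f(n)=O(n^2)$. This is still the best upper bound; see the recent discussion
by Ryn and Kozik \cite{RK26}.

For $n$-uniform hypergraphs, polynomial lower bounds have long been available.
Beck \cite{Be78} showed that such a hypergraph without Property B has
$q(H)\ge n^{1/3-o(1)}$, and Radhakrishnan and Srinivasan \cite{RS00} raised this to
\begin{equation}\label{rs}
q(H)=\Omega\Big(\sqrt{n/\log n}\Big).
\end{equation}
Cherkashin and Kozik \cite{CK15}, following Pluh\'ar \cite{Pl09}, later derived
(\ref{rs}) by coloring greedily along a random ordering of the vertices.

\subsection{Non-uniform hypergraphs}

Much less has been known when edges of different sizes are allowed. Erd\H{o}s
\cite{Er63} asked whether $f(n)$ is unbounded (see also Erd\H{o}s and Lov\'asz
\cite{EL75}). Beck \cite{Be78} confirmed this with the bound
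$f(n)=\Omega(\log^*n)$. Forty years later Duraj, Gutowski and Kozik
\cite{DGK18} proved
\begin{equation}\label{dgk}
f(n)=\Omega(\log n),
\end{equation}
and a simpler proof of (\ref{dgk}) appeared in \cite{RS21}. For linear
hypergraphs, Shabanov \cite{Sh15} obtained a bound of order $\sqrt n$. To our
knowledge (\ref{dgk}) is the best general bound in the literature, which leaves
the following question.

\medskip
\noindent $(i)$ Does $f(n)$ grow like a power of $n$, as its uniform counterpart does?
\medskip

We show that it does, with the same exponent as in (\ref{rs}). The result holds
in a form in which each edge is weighted according to its own size.

\begin{theorem}\label{main}
For every $\alpha<1/2$ there is a constant $c>0$ such that every hypergraph $H$ with
$$\sum_{E\in\cE}\frac{2^{-|E|}}{|E|^{\alpha}}\le c$$
is $2$-colorable.
\end{theorem}

\begin{theorem}\label{fn}
As $n\to\infty$,
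$$f(n)\ge\sqrt n\,\exp\Big(-O\big((\log n)^{2/3}(\log\log n)^{1/3}\big)\Big)
=n^{1/2-o(1)}.$$
\end{theorem}

Thus $f(n)=n^{\Theta(1)}$. We do not determine the exponent, which is open for
uniform hypergraphs too.

\subsection{More colors}

The theorem of Shabanov \cite{Sh15} covers any number of colors: a linear
hypergraph with edges of size at least $n$ is $r$-colorable if
$\sum_Er^{1-|E|}\le c\sqrt n$. This suggests a second question.

\medskip
\noindent $(ii)$ Does such a bound hold for $r$ colors without linearity?
\medskip

It does, with an arbitrarily small loss in the exponent.

\begin{theorem}\label{rcol}
For every $\alpha<1/2$ there is a constant $c>0$ such that, for all $r\ge2$,
every hypergraph $H$ with $\sum_{E\in\cE}r^{1-|E|}|E|^{-\alpha}\le c$ is
$r$-colorable.
\end{theorem}

Our approach resembles the work of Dutta, Mubayi and Subramanian \cite{DMS12}
on independent sets. In an ordering of $V$, they call an edge \emph{backward} at
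its last vertex. They extend the Caro--Wei argument by keeping the vertices
with few backward edges, and then treat the resulting sparse instance in a
second stage. This gives bounds in terms of the whole degree sequence. Our proof also
has two stages, and gives bounds in terms of the sequence of edge sizes. The first stage finds a fractional
coloring in which each vertex has few dangerous backward edges in expectation.
The second stage, which is the main work, rounds it. Both stages are carried out by minimization,
and no theorem of \cite{DMS12} is used.

Several other ingredients have precedents. The expected number of monochromatic
edges is the potential of Erd\H{o}s and Selfridge \cite{ES73}. Removing heavily
loaded vertices from edges goes back to \cite{EL75}, and reading off structure
from an extremal weighting to Motzkin and Straus \cite{MS65}. The concavity of
a monomial when two variables move in opposite directions underlies pipage
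rounding \cite{AS04}. Choosing the covariance of a perturbation is standard in
discrepancy theory \cite{Ba10}.

Section \ref{sec:load} states the main technical result, Theorem \ref{tech},
and carries out the first stage. Section \ref{sec:first} introduces the
potential, and Section \ref{sec:second} shows that its minimizers are
essentially integral. Theorems \ref{main}--\ref{rcol} are deduced in Section
\ref{sec:bounds}. Section \ref{sec:ex} contains examples, and Section
\ref{sec:concl} some open problems. Two elementary inequalities are left to the
Appendix.

\section{Backward edges: a fractional coloring with small loads}\label{sec:load}

We begin with a calculation that explains the exponent $1/2$. Order and
$2$-color $V$ uniformly at random. Call $E$ \emph{dangerous} at $v$ if it is
backward at $v$ and $E\setminus\{v\}$ is monochromatic. A vertex can repair one
dangerous edge by its choice of color, so the relevant count is that of pairs.
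Let $E,E'$ be edges of size at least $2$ with $E\cap E'=\{v\}$. As in
\cite[Section 3]{DMS12}, both are backward at $v$ with probability
$1/(|E|+|E'|-1)$. So both are dangerous at $v$ with probability
$$\frac{2^{2-|E|}\,2^{2-|E'|}}{|E|+|E'|-1}\le
16\,\frac{2^{-|E|}}{\sqrt{|E|}}\cdot\frac{2^{-|E'|}}{\sqrt{|E'|}},$$
and the expected number of such pairs is at most $8q_{1/2}(H)^2$. This is consistent with
discounting each edge by the square root of its size, and controlling the sum
of the squares of the resulting vertex loads.

For the rest of the proof fix $0<\eps\le1/10$, and set
\begin{equation}\label{par}
\alpha=\frac12-2\eps,\qquad \gamma=\frac{\eps^2}{10},\qquad
M=\gamma^{-3/\gamma},\qquad b=\alpha\Big(1+\frac1\eps\Big).
\end{equation}
Note that $2M^{-1/2}\le\gamma$, that $2\eps b\le1-3\eps$, and that
$(b+1)/M\le\eps$.

It is convenient to separate the two colors. Let $\cR$ and $\cB$ be families of
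subsets of $V$. A red/blue coloring is \emph{proper} if no member of $\cR$ is
all red and no member of $\cB$ is all blue.

\begin{definition}
A \emph{clause} $C$ is a member of $\cR$, with sign $\sigma_C=1$, or a member of
$\cB$, with sign $\sigma_C=-1$. A set in both families gives two clauses. A
\emph{piece} $S$ is a subset, possibly empty, of a specified clause $C(S)$, and
$\sigma_S=\sigma_{C(S)}$. Pieces of different clauses are distinct, and each
clause is a piece of itself.

A \emph{fractional coloring} is a point $x\in[0,1]^V$. Put $\psi_v=x_v(1-x_v)$,
and call $v$ \emph{free} if $\psi_v>0$. For a piece $S$, let $p_{Sv}=x_v$ if
$\sigma_S=1$ and $p_{Sv}=1-x_v$ otherwise. Define
$$\ell_{Sv}=1-p_{Sv},\qquad w_S=\prod_{v\in S}p_{Sv},\qquad
L_S=M+\sum_{v\in S}\ell_{Sv},\qquad W(x)=\sum_Cw_CL_C^{-\alpha},$$
where the last sum is over clauses.
\end{definition}

If each $v$ is red with probability $x_v$, independently, then $w_C$ is the
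probability that $C$ is violated. The quantity $L_C$ plays the role of its size.

\begin{theorem}\label{tech}
If $W(x)<M^{-4}/3$ for some $x\in[0,1]^V$, then there is a proper coloring.
\end{theorem}

The following derivatives will be used twice. Let $g=w_SL_S^{-c}$ with $c>0$,
suppose that $w_S>0$, and let $u,v$ be distinct free vertices of $S$. Then
\begin{equation}\label{d1}
\frac{\partial g}{\partial x_v}=\sigma_S\,g\Big(\frac1{p_{Sv}}+\frac c{L_S}\Big),
\qquad
\frac{\partial^2g}{\partial x_u\partial x_v}\ge\frac g{p_{Su}p_{Sv}},
\end{equation}
\begin{equation}\label{d2}
0\le\psi_v\frac{\partial^2g}{\partial x_v^2}
=g\,\ell_{Sv}\Big(\frac{2c}{L_S}+\frac{c(c+1)p_{Sv}}{L_S^2}\Big)
\le2c\Big(1+\frac{c+1}{2M}\Big)\frac{g\,\ell_{Sv}}{L_S}.
\end{equation}
The mixed derivative is positive for both signs of $S$.

Define the \emph{load} of $v$ to be
$G_v=\sum_{C\ni v}L_C^{-\alpha}\prod_{u\in C\setminus\{v\}}p_{Cu}$. This is the
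expected discounted number of clauses that are dangerous at $v$ when $v$ comes
last. The next theorem is our first stage.

\begin{theorem}\label{load}
Let $x$ minimize $W$ on $[0,1]^V$, and let $W_0=W(x)$. Then $G_v\le6W_0$ for
every free $v$, and $\sum_v\psi_vG_v^2\le8W_0^2$.
\end{theorem}

\begin{proof}
A clause with $w_C=0$ has a zero factor at a vertex that is not free. It
contributes nothing to the loads of free vertices or to derivatives in free
coordinates, so we ignore it. Below, $u$ and $v$ range over free vertices. Put
$y_C=w_CL_C^{-\alpha}$.

Write $G_v=G_v^++G_v^-$ according to the signs of the clauses. We have
$\partial W/\partial x_v=0$ and $\alpha/L_C\le1/p_{Cv}$, so (\ref{d1}) shows that
each of $G_v^+,G_v^-$ is at most twice the other. One of them is at most $2W_0$,
because $\max\{x_v,1-x_v\}\ge1/2$. Hence $G_v\le6W_0$.

Let $a_{Cv}=\sqrt{\psi_v}/p_{Cv}$ for $v\in C$, and $a_{Cv}=0$ otherwise. Put
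$D_v=\sum_Cy_Ca_{Cv}=\sqrt{\psi_v}\,G_v$ and $Q=\sum_vD_v^2$. The matrix
$$N_{uv}=\sqrt{\psi_u\psi_v}\,\frac{\partial^2W}{\partial x_u\partial x_v}$$
is positive semidefinite. By (\ref{d2}) its trace is at most $2W_0$, and by
(\ref{d1}) we have $N_{uv}\ge\sum_Cy_Ca_{Cu}a_{Cv}$ for $u\ne v$. Also
$\sum_Cy_Ca_{Cv}^2\le G_v\le6W_0$. Therefore
$$\sum_Cy_C(a_C\cdot D)^2\le D^{\top}ND+6W_0Q\le8W_0Q.$$
Since $Q=\sum_Cy_C(a_C\cdot D)$, the Cauchy--Schwarz inequality gives
$Q^2\le W_0\cdot8W_0Q$.
\end{proof}

\section{The potential: first-order conditions}\label{sec:first}

In the second stage we let the discounts vary, and we allow a clause to be
replaced by a mixture of its pieces.

\begin{definition}
A \emph{configuration} $(x,\lambda,\theta)$ consists of a fractional coloring $x$
and numbers $\lambda_S\ge0$, $\theta_S>0$ for all pieces $S$, such that
$\sum_{S:\,C(S)=C}\lambda_S=1$ for each clause $C$. Put
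$$y_S=\lambda_S\theta_Sw_S,\qquad
z_S=\lambda_S\theta_S^{-1/\eps}w_SL_S^{-b},\qquad
Y_C=\sum_{S:\,C(S)=C}y_S,$$
and from now on let the load be
$G_v=\sum_{S\ni v}\lambda_S\theta_S\prod_{u\in S\setminus\{v\}}p_{Su}$.
The \emph{potential} is $\Phi=\Phi_1+\Phi_2+\Phi_3$, where
$$\Phi_1=\frac1{2+\gamma}\sum_v\psi_vG_v^{2+\gamma},\qquad
\Phi_2=\frac1{(2+\gamma)M}\sum_CY_C^{2+\gamma},\qquad
\Phi_3=\eps\sum_Sz_S.$$
A piece is \emph{live} if $\lambda_Sw_S>0$.
\end{definition}

The term $\Phi_1$ is the count of pairs of dangerous edges, with a slightly
larger exponent. The term $\Phi_3$ charges for the discounts, and $\Phi_2$ makes
a violated clause expensive. A piece that is not live contributes nothing to
$\Phi$: either $\lambda_S=0$, or $p_{Su}=0$ for some $u\in S$, in which case $S$
can affect only the load of $u$, and $\psi_u=0$. This remains so when free
coordinates are varied.

\begin{lemma}\label{exist}
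The potential attains its minimum. If $W(x)\le1/10$ for some $x$, then
$\min\Phi\le W(x)$.
\end{lemma}

\begin{proof}
Take a minimizing sequence along which $x$ and $\lambda$ converge. If
$\lambda_Sw_S$ has a positive limit, then $\Phi_2$ bounds $\theta_S$ from above
and $\Phi_3$ bounds it away from zero. Passing to a subsequence, all these
$\theta_S$ converge in $(0,\infty)$. Set $\theta_S=1$ for the other pieces. They
are not live in the limit, and removing their contributions along the sequence
can only decrease $\Phi$. So the limit configuration is a minimizer.

For the second assertion take the point from Theorem \ref{load}, and set
$\lambda_C=1$ and $\theta_C=L_C^{-\alpha}$ for each whole clause $C$. Then
$y_C=z_C=w_CL_C^{-\alpha}$, and the two definitions of the load agree. As
$W_0\le1/10$, we get $\Phi\le4W_0^2+W_0^2+\eps W_0\le W_0$.
\end{proof}

Fix a minimizer of $\Phi$ until the end of Section \ref{sec:second}. Let $U$ be
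the set of free vertices that lie in a live piece, so that $G_u>0$ for $u\in U$.
Define
$$F_v=G_v^{1+\gamma},\qquad \delta_S=\frac{Y_{C(S)}^{1+\gamma}}M,\qquad
\rho_S=\delta_S+\sum_{v\in S}\ell_{Sv}F_v.$$
If $S$ is live, then $\rho_S>0$, and $\ell_{Sv}=0$ for all $v\in S\setminus U$.

\begin{lemma}\label{first}
Every live piece $S$ satisfies $z_S=y_S\rho_S$, and
$$\delta_S\le F_u\le(1+\eps+\gamma)\rho_S\qquad\text{for all }u\in S\cap U.$$
\end{lemma}

\begin{proof}
For a piece $T$ with $w_T>0$ consider the convex function
$h_T(t)=w_T(t\rho_T+\eps t^{-1/\eps}L_T^{-b})$ of $t>0$, with $\rho_T$ held fixed.
Differentiation gives
$$\frac{\partial\Phi}{\partial\lambda_T}=h_T(\theta_T),\qquad
\frac{\partial\Phi}{\partial\theta_T}=\lambda_Th_T'(\theta_T).$$
If $T$ is live, then $h_T'(\theta_T)=0$. This says that $z_T=y_T\rho_T$, and it
shows that $\theta_T$ minimizes $h_T$.

Let $S$ be live, and let $T$ be another piece of the same clause with $w_T>0$.
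Moving a little mass from $\lambda_S$ to $\lambda_T$ cannot decrease $\Phi$, so
$h_S(\theta_S)\le h_T(\theta_T)$. If $T$ is live, then
$h_T(\theta_T)\le h_T(\theta_S)$. If not, then $\lambda_T=0$, and we may first
reset $\theta_T$ to $\theta_S$ without changing $\Phi$. In both cases
$h_S(\theta_S)\le h_T(\theta_S)$. Since $\theta_S^{-1/\eps}=\theta_S\rho_SL_S^b$,
this reads
\begin{equation}\label{exch}
(1+\eps)w_S\rho_S\le w_T\big(\rho_T+\eps\rho_S(L_S/L_T)^b\big).
\end{equation}

Now let $u\in S\cap U$, and write $p=p_{Su}$, $\ell=1-p$. For
$T=S\setminus\{u\}$ we have $w_S=pw_T$, $\rho_T=\rho_S-\ell F_u$ and
$(L_S/L_T)^b\le e^{b\ell/M}\le1+2b\ell/M$. Substituting in (\ref{exch}) and
dividing by $\ell$ gives
$$F_u\le(1+\eps+2\eps b/M)\rho_S\le(1+\eps+\gamma)\rho_S.$$

For the lower bound let $C=C(S)$. If every live piece of $C$ contains $u$, then
$G_u\ge Y_C$, and so $F_u\ge\delta_S$. Otherwise let $S'$ be a live piece of $C$
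that omits $u$, and apply (\ref{exch}) to $S'$ and $T=S'\cup\{u\}$. As
$L_T\ge L_{S'}$, we get
$(1+\eps)\rho_{S'}\le p\big((1+\eps)\rho_{S'}+\ell F_u\big)$. Hence
$pF_u\ge(1+\eps)\rho_{S'}\ge\delta_{S'}=\delta_S$.
\end{proof}

\section{The potential: second-order conditions}\label{sec:second}

This section proves the following statement about the minimizer.

\begin{theorem}\label{integral}
No live piece contains a free vertex; that is, $U=\emptyset$.
\end{theorem}

The idea is to perturb the coordinates in $U$ at random. This decreases the
factors $\psi_v$ on average, but it also makes the loads fluctuate, which is
costly when pieces share two or more vertices. We cancel that cost by giving the
vertices of each piece negatively correlated increments. Negative correlation
does not increase the expectation of any $w_S$ to second order, however large $S$
is. For this reason edges of all sizes can be treated together.

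Suppose that $U\ne\emptyset$. In this section $S,T$ range over live pieces and
$i,u,v$ over $U$. Put
$$\omega_u=G_u^\gamma,\qquad s_u=\sqrt{\psi_u\omega_u},\qquad D_u=s_uG_u,\qquad
a_{Su}=\begin{cases}s_u/p_{Su}&\text{if }u\in S,\\0&\text{otherwise.}\end{cases}$$
Then
\begin{equation}\label{ids}
D_u=\sum_Sy_Sa_{Su},\qquad\text{and for }u\in S,\quad
a_{Su}D_u=\ell_{Su}F_u,\quad a_{Su}^2=\frac{\omega_u\ell_{Su}}{p_{Su}}.
\end{equation}
Let $\Gamma$ be the symmetric $U\times U$ matrix with zero diagonal and
$$\Gamma_{uv}=\sum_T\sigma_Ty_Ta_{Tu}a_{Tv}\qquad(u\ne v).$$
Write $\partial_u=s_u\,\partial/\partial x_u$, where $s_u$ is held at its value
at the minimizer. Near that point $\Phi$ is a smooth function of
$(x_u)_{u\in U}$, so the matrix $N=(\partial_u\partial_v\Phi)$ is positive
semidefinite. Finally let
$$\kappa=\frac\gamma{1+\gamma},\qquad \beta=\frac{1+\gamma}{1+\eps}<1,\qquad
A=2\eps b\Big(1+\frac{b+1}{2M}\Big)\le(1-3\eps)(1+\eps)<1-2\eps.$$
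Note that $\omega_u=F_u^\kappa$.

\begin{lemma}\label{hess}
The matrix $K=N-(1+\gamma)\Gamma^2$ satisfies
\begin{equation}\label{off}
K_{uv}\ge\sum_Ty_Ta_{Tu}a_{Tv}\big((1+\eps)\rho_T-p_{Tu}F_u-p_{Tv}F_v\big)
\qquad(u\ne v),
\end{equation}
\begin{equation}\label{diag}
-\omega_uD_u^2\le K_{uu}\le-(1-2\gamma)\omega_uD_u^2
+A\,\omega_u\sum_{T\ni u}\frac{y_T\rho_T\ell_{Tu}}{L_T}.
\end{equation}
\end{lemma}

\begin{proof}
We treat the three terms of $\Phi$ in turn.

The load $G_i$ is multilinear in $x$ and does not involve $x_i$. We have
$s_i\partial_uG_i=\Gamma_{iu}$. Also $s_i\partial_u\partial_vG_i$ equals
$\sum_Ty_Ta_{Ti}a_{Tu}a_{Tv}$ when $i,u,v$ are distinct, and is zero otherwise.
So for $u\ne v$,
$$\partial_u\partial_v\Phi_1=(1+\gamma)(\Gamma^2)_{uv}
+\sum_Ty_Ta_{Tu}a_{Tv}\sum_{i\ne u,v}a_{Ti}D_i
+\big((1-2x_u)F_u+(1-2x_v)F_v\big)\Gamma_{uv}.$$
By (\ref{ids}) and the identity $\sigma_T(1-2x_u)=\ell_{Tu}-p_{Tu}$, this becomes
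$$\partial_u\partial_v\Phi_1=(1+\gamma)(\Gamma^2)_{uv}
+\sum_Ty_Ta_{Tu}a_{Tv}\big(\rho_T-\delta_T-p_{Tu}F_u-p_{Tv}F_v\big).$$
On the diagonal,
$$\partial_u^2\Phi_1=(1+\gamma)(\Gamma^2)_{uu}-\frac2{2+\gamma}\,\omega_uD_u^2.$$

Next, for all $u$ and $v$,
$$\partial_u\partial_v\Phi_2=\frac1M\sum_C
\Big((1+\gamma)Y_C^\gamma\,\partial_uY_C\,\partial_vY_C
+Y_C^{1+\gamma}\,\partial_u\partial_vY_C\Big).$$
We have $\partial_uY_C\,\partial_vY_C\ge0$, since all pieces of $C$ have the same
sign. So for $u\ne v$ the right side is at least
$\sum_Ty_Ta_{Tu}a_{Tv}\delta_T$. If $\partial_uY_C\ne0$, then some live piece of
$C$ contains $u$. Lemma \ref{first} then gives $Y_C^{1+\gamma}\le MF_u$, and so
$Y_C^\gamma/M\le M^{\kappa-1}\omega_u\le M^{-1/2}\omega_u$. As
$\partial_u^2Y_C=0$ and $\sum_C|\partial_uY_C|=D_u$, we obtain
$$0\le\partial_u^2\Phi_2\le2M^{-1/2}\omega_uD_u^2\le\gamma\,\omega_uD_u^2.$$

Last, apply (\ref{d1}) and (\ref{d2}) with $c=b$, and use $z_T=y_T\rho_T$. This gives
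$$\partial_u\partial_v\Phi_3\ge\eps\sum_Ty_T\rho_Ta_{Tu}a_{Tv}\quad(u\ne v),\qquad
0\le\partial_u^2\Phi_3\le A\,\omega_u\sum_{T\ni u}\frac{y_T\rho_T\ell_{Tu}}{L_T}.$$
Adding the three contributions, with $1-\gamma\le2/(2+\gamma)\le1$, proves the lemma.
\end{proof}

We need two inequalities for real numbers, whose proofs are in the Appendix.
Let $\chi(t)=t$ for $0<t\le1$, and $\chi(t)=2-1/t$ for $t\ge1$.

\begin{lemma}\label{point}
Let $0<p<1$, $\ell=1-p$, $\omega,F,\rho>0$ and $a=\sqrt{\omega\ell/p}$. If
$X^-\ge0$ and $0\le X^+\le a(\rho-\ell F)$, then
$$2aF(pX^++\ell X^-)-(X^+-X^-)^2+\omega\ell^2F^2
\le\rho\big(2aX^-+\omega\ell F\chi(F/\rho)\big).$$
\end{lemma}

\begin{lemma}\label{piece}
Let $\ell_u>0$ and $0<\phi_u\le1+\eps+\gamma$, for $u$ in a finite set, and put
$L=M+\sum_u\ell_u$. Suppose that $\delta+\sum_u\ell_u\phi_u=1$, where
$0\le\delta\le\phi_u$ for all $u$. Then
$$\frac{1-2\eps}L\sum_u\ell_u\phi_u^\kappa\le
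\sum_u\ell_u\phi_u^{1+\kappa}\big(1-2\gamma-\beta\chi(\phi_u)\big).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{integral}]
Regard $a_S$ as a vector in $\mathbb R^U$, and put
$$P=\sum_S\frac{y_S}{\rho_S}\,a_Sa_S^{\top}.$$
By (\ref{ids}), $\sum_ua_{Su}D_u\le\rho_S$. So for every $\xi\in\mathbb R^U$ the
Cauchy--Schwarz inequality gives
$$\xi^{\top}P\xi\le\sum_Sy_S\sum_u\frac{a_{Su}\xi_u^2}{D_u}=\sum_u\xi_u^2.$$
Thus $I-\beta P$ is positive semidefinite; it is the covariance of our
perturbation. Since $N$ is also positive semidefinite,
\begin{equation}\label{psd}
\tr N-\beta\tr(PN)\ge0.
\end{equation}

We now bound $\tr(PN)$ from below. Let
$$J_{ST}=\sum_{u\ne v}a_{Su}a_{Tu}a_{Sv}a_{Tv},\qquad
J^\pm=\sum_{S,T:\ \sigma_T=\pm\sigma_S}y_Sy_TJ_{ST},$$
where all sums are over ordered pairs. Then $\tr\Gamma^2=J^+-J^-$. For $u\in S$ put
$$X^\pm_{Su}=\sum_{T:\ \sigma_T=\pm\sigma_S}y_Ta_{Tu}\sum_{v\ne u}a_{Tv}a_{Sv}.$$
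These numbers are nonnegative, and
$$(\Gamma a_S)_u=\sigma_S(X^+_{Su}-X^-_{Su}),\qquad
J^-=\sum_Sy_S\sum_{u\in S}a_{Su}X^-_{Su}.$$
If $\sigma_T=\sigma_S$, then $a_{Tu}$ is either $0$ or $a_{Su}$. Hence
\begin{equation}\label{xplus}
X^+_{Su}\le a_{Su}\sum_{v\ne u}a_{Sv}D_v\le a_{Su}(\rho_S-\ell_{Su}F_u).
\end{equation}

We have $a_S^{\top}Na_S\ge\sum_{u\in S}(\Gamma a_S)_u^2+a_S^{\top}Ka_S$. Apply
(\ref{off}) and the lower bound in (\ref{diag}), noting that $p_{Tu}$ equals
$p_{Su}$ if $\sigma_T=\sigma_S$ and $\ell_{Su}$ otherwise. The result is
\begin{align*}
a_S^{\top}Na_S\ \ge\ &(1+\eps)\sum_Ty_T\rho_TJ_{ST}\\
&-\sum_{u\in S}\Big[2a_{Su}F_u\big(p_{Su}X^+_{Su}+\ell_{Su}X^-_{Su}\big)
-(X^+_{Su}-X^-_{Su})^2+\omega_u\ell_{Su}^2F_u^2\Big].
\end{align*}
By (\ref{ids}) and (\ref{xplus}), Lemma \ref{point} applies to each bracket.
Multiply by $y_S/\rho_S$ and sum over $S$. With
$$Z=\sum_Sy_S\sum_{u\in S}\omega_u\ell_{Su}F_u\,\chi(F_u/\rho_S),$$
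we get
$$\tr(PN)\ge(1+\eps)\sum_{S,T}y_Sy_TJ_{ST}\frac{\rho_T}{\rho_S}-2J^--Z.$$
Since $J_{ST}=J_{TS}\ge0$ and $\rho_T/\rho_S+\rho_S/\rho_T\ge2$, the double sum
is at least $J^++J^-$. Therefore
$$\tr(PN)\ge(1+\eps)(J^+-J^-)-Z=(1+\eps)\tr\Gamma^2-Z.$$

Substitute this in (\ref{psd}). As $\tr N=(1+\gamma)\tr\Gamma^2+\tr K$ and
$\beta(1+\eps)=1+\gamma$, the terms in $\tr\Gamma^2$ cancel, leaving
$\tr K+\beta Z\ge0$. Now use the upper bound in (\ref{diag}), together with
$D_u^2=\sum_{S\ni u}y_S\ell_{Su}F_u$. In terms of $\phi_{Su}=F_u/\rho_S$ this gives
$$0\le\sum_Sy_S\rho_S^{1+\kappa}\bigg[\frac A{L_S}\sum_{u\in S}\ell_{Su}\phi_{Su}^\kappa
-\sum_{u\in S}\ell_{Su}\phi_{Su}^{1+\kappa}
\big(1-2\gamma-\beta\chi(\phi_{Su})\big)\bigg].$$
By Lemma \ref{first}, each $S$ satisfies the hypotheses of Lemma \ref{piece} with
$\delta=\delta_S/\rho_S$. Because $A<1-2\eps$, the bracket is negative when $S$
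meets $U$. It is zero otherwise. Some live piece meets $U$, so we have a
contradiction.
\end{proof}

\section{Lower bounds for non-uniform hypergraphs}\label{sec:bounds}

We first finish the proof of the technical theorem. The three results of the
Introduction then follow from one argument.

\begin{proof}[Proof of Theorem \ref{tech}]
By Lemma \ref{exist} there is a minimizer $(x,\lambda,\theta)$ with
$\Phi<M^{-4}/3$. Color $v$ red if $x_v=1$, and blue otherwise. Suppose that a
clause $C$ is violated. Then $p_{Cv}>0$ for all $v\in C$, so every piece $S$ of
$C$ with $\lambda_S>0$ is live. By Theorem \ref{integral} such a piece has no
free vertex, and hence $w_S=1$ and $L_S=M$. Thus $Y_C=\sum_S\lambda_S\theta_S$,
where the sum is over the pieces of $C$. By the convexity of $t\mapsto t^{-1/\eps}$,
$$\Phi\ge\frac{Y_C^{2+\gamma}}{3M}+\eps M^{-b}Y_C^{-1/\eps}.$$
If $Y_C\ge1/M$, the first term is at least $M^{-4}/3$. If $Y_C<1/M$, the second
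term is at least $\eps$, because $b\le1/\eps$. Both cases contradict
$\Phi<M^{-4}/3$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main}, \ref{fn} and \ref{rcol}]
Decreasing $\alpha$ strengthens the hypotheses of Theorems \ref{main} and
\ref{rcol}. So we may assume that $\alpha=1/2-2\eps$ with $0<\eps\le1/10$. We show
that $H$ is $r$-colorable whenever
\begin{equation}\label{suff}
\sum_{E\in\cE}r^{1-|E|}|E|^{-\alpha}\le2M^{-5}.
\end{equation}

Split the colors into two groups, of sizes $r_1=\lfloor r/2\rfloor$ and
$r_2=\lceil r/2\rceil$. Each vertex picks one candidate color from each group,
all picks being uniform and independent. Let $\cR$ consist of the edges whose
vertices all have the same first candidate, and $\cB$ of those whose vertices all
have the same second candidate. An edge $E$ lies in these families with
probabilities $r_1^{1-|E|}$ and $r_2^{1-|E|}$, respectively.

Take $x_v=r_1/r\in[1/3,1/2]$ for all $v$. Then $L_C\ge|C|/3$ for every clause, so
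$$\mathbb E\,W(x)\le\sum_{E\in\cE}\sum_{j=1}^2r_j^{1-|E|}
\Big(\frac{r_j}r\Big)^{|E|}\Big(\frac3{|E|}\Big)^\alpha
\le2\sum_{E\in\cE}r^{1-|E|}|E|^{-\alpha}<\frac{M^{-4}}3.$$
For some choice of the candidates, Theorem \ref{tech} therefore gives a proper
red/blue coloring. Give each red vertex its first candidate and each blue vertex
its second. A monochromatic edge would be an all-red member of $\cR$ or an
all-blue member of $\cB$, so there is none. Thus (\ref{suff}) suffices, and
Theorems \ref{main} and \ref{rcol} hold with $c=M^{-5}$.

If all edges have size at least $n$, then $q_\alpha(H)\le n^{-\alpha}q(H)$. So
by (\ref{par}), for every $\eps\le1/10$,
$$f(n)\ge M^{-5}n^{1/2-2\eps}
=\sqrt n\,\exp\Big(-2\eps\log n-\frac{150}{\eps^2}\log\frac{10}{\eps^2}\Big).$$
Taking $\eps=(\log\log n/\log n)^{1/3}$ for large $n$ proves Theorem \ref{fn}.
\end{proof}

\section{Constructions comparing minimum size and size sequence bounds}\label{sec:ex}

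The first example below shows that Theorem \ref{main} says more than any bound on
$f(n)$ can. The other two show limits on how far our results can be extended.

\begin{enumerate}
\item[(i)] For each $j\in\{n,2n,4n,\dots,2^sn\}$ take $\lfloor2^jj^{1/3}\rfloor$
edges of size $j$, placed arbitrarily on a common vertex set. Then
$$q_{2/5}(H)\le\sum_{i\ge0}(2^in)^{-1/15}=O(n^{-1/15}).$$
Once $n$ exceeds an absolute constant, $H$ is $2$-colorable for every $s$. Yet
its smallest edge has size $n$, and $q(H)\ge(2^sn)^{1/3}-1$ is unbounded as $s$
grows.

\item[(ii)] The non-$2$-colorable $n$-uniform hypergraphs of \cite{Er64} have
$q_\alpha(H)=O(n^{2-\alpha})$. So Theorem \ref{main} fails for every $\alpha>2$.

\item[(iii)] Theorem \ref{tech} needs each clause to forbid a single color. If
clauses could forbid arbitrary patterns, then the $2^n$ patterns on $n$ vertices
would exclude every coloring, although $W=(M+n/2)^{-\alpha}\to0$ at
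$x\equiv1/2$. The restriction enters the proof through the positivity of the
mixed derivatives, as in (\ref{d1}).
\end{enumerate}

\section{Concluding Remarks}\label{sec:concl}

We now know that $n^{1/2-o(1)}\le f(n)\le O(n^2)$. For uniform hypergraphs
Theorem \ref{fn} is slightly weaker than (\ref{rs}). It would be interesting to
decide whether Theorem \ref{main} holds at $\alpha=1/2$, as the calculation in
Section \ref{sec:load} suggests. Our loss comes from pieces in which a few
vertices carry much of $\rho_S$, so that $\chi(\phi_u)$ is not small in Lemma
\ref{piece}. The exponent $2+\gamma$ lets these vertices move faster than the
others, and $\eps$ pays for the extra convexity.

It also remains open whether mixing edge sizes can help at all, that is, whether
$f(n)$ has a smaller order of magnitude than the corresponding infimum over
$n$-uniform hypergraphs. Finally, our argument uses global minimizers, and we
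have not analyzed an algorithm for finding the coloring.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{point}]
Put $t=apF$ and $\tau=t-a\max\{F-\rho,0\}$. Since
$(X^+-X^-)^2\ge2\tau(X^+-X^-)-\tau^2$, the left side of the inequality is at most
$$2(a\ell F+\tau)X^-+\Lambda,\qquad\text{where}\quad
\Lambda=2(t-\tau)X^++\tau^2+\omega\ell^2F^2.$$
Here $a\ell F+\tau=a\min\{F,\rho\}\le a\rho$. So it suffices to prove that
$\Lambda\le\omega\ell F\rho\,\chi(F/\rho)$. Observe that
$$t^2+\omega\ell^2F^2=\omega\ell pF^2+\omega\ell^2F^2=\omega\ell F^2.$$
If $F\le\rho$, then $\tau=t$ and $\Lambda=\omega\ell F^2$, as required. If
$F>\rho$, then $\tau=a(\rho-\ell F)\ge X^+$, and hence
$2(t-\tau)X^++\tau^2\le t^2-(t-\tau)^2$. Using $a^2\ge\omega\ell$, we conclude that
$$\Lambda\le\omega\ell F^2-a^2(F-\rho)^2\le\omega\ell(2F\rho-\rho^2)
=\omega\ell F\rho\,\chi(F/\rho).$$
This proves the lemma.
\end{proof}

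\begin{proof}[Proof of Lemma \ref{piece}]
We may assume that the index set is nonempty. Put $g(\phi)=1-3\gamma-\beta\chi(\phi)$.
The function $\chi$ is increasing and $1$-Lipschitz, and
$$\frac{\chi(1+\eps)}{1+\eps}=1-\Big(\frac\eps{1+\eps}\Big)^2\le1-8\gamma.$$
So for $\phi\le1+\eps+\gamma$ we have
$\beta\chi(\phi)\le(1+\gamma)(1-7\gamma)\le1-6\gamma$, that is, $g(\phi)\ge3\gamma$.
Let $m=\frac1L\sum_u\ell_u\phi_u$, so that $0<m\le1/M$.

\medskip
\noindent{\bf Claim.} For $0<\phi\le1+\eps+\gamma$,
$$\phi^{1+\kappa}g(\phi)\ge(1-2\eps)\,m^\kappa\big((1+\kappa)\phi-\kappa m\big).$$

\noindent{\bf Proof of Claim.} If $\phi\le\eps$, then
$g(\phi)\ge1-3\gamma-\eps\ge1-2\eps$, and the claim follows because the convex
function $\phi^{1+\kappa}$ lies above its tangent at $m$. Suppose that
$\phi>\eps$. From $\eps M\ge\gamma^{-2/\gamma}$ and $\kappa\ge\gamma/2$ we get
$(\eps M)^\kappa\ge1/\gamma$. Hence
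$$\phi^\kappa g(\phi)\ge3\gamma\eps^\kappa\ge3M^{-\kappa}\ge(1+\kappa)m^\kappa,$$
which implies the claim.

\medskip
Apply the claim to each $\phi_u$ and sum with weights $\ell_u$. As
$\sum_u\ell_u\le L$, this gives
\begin{equation}\label{last}
\sum_u\ell_u\phi_u^{1+\kappa}g(\phi_u)\ge(1-2\eps)Lm^{1+\kappa}.
\end{equation}
The concavity of $\phi^\kappa$ gives $\sum_u\ell_u\phi_u^\kappa\le Lm^\kappa$.
Using $1=\delta+Lm$, $\delta\le\phi_u$ and $1/L\le\gamma$, we obtain
$$\frac1L\sum_u\ell_u\phi_u^\kappa
=\frac\delta L\sum_u\ell_u\phi_u^\kappa+m\sum_u\ell_u\phi_u^\kappa
\le\gamma\sum_u\ell_u\phi_u^{1+\kappa}+Lm^{1+\kappa}.$$
Multiplying by $1-2\eps$ and applying (\ref{last}) completes the proof.
\end{proof}

\end{document}
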